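\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cP{\mathcal P}
\def\sG{\mathsf G}
\def\sD{\mathsf D}
\def\one{\mathbf 1}
\def\ri{\mathrm i}
\def\dr{\mathrm{dr}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\dist{\operatorname{dist}}
\def\la{\lambda}
\def\bla{\boldsymbol\lambda}
\def\eps{\varepsilon}

\begin{document}
\begin{center}
{\large\bf Equilibrium fluctuations of the hyperbolic Calogero fluid}
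\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Calogero fluid consists of classical particles on the line that repel each other through the pair potential $1/\sinh^2$. We prove that, in the bulk of a generalized Gibbs ensemble, the space-time fluctuations of its conserved charges and their currents converge on the Euler scale to the Gaussian field predicted by generalized hydrodynamics. In particular, a tagged particle converges to a Brownian motion with an explicit diffusion constant. Along the way we prove Spohn's formulae for the free energy, the Lax density of states and the average currents. No smallness of the density, the inverse temperature or the coupling is assumed. Previously, fluctuation results of this kind for Hamiltonian systems at positive density covered hard rods and the Toda lattice in thermal equilibrium at sufficiently small density.
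\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}

A basic task of statistical mechanics is to derive the large scale behaviour of a fluid from Newton's equations. Near equilibrium, the fluctuations of the conserved fields should be Gaussian and should be transported by the linearized Euler equations. For an integrable fluid there are infinitely many such fields, and the relevant equations are those of generalized hydrodynamics \cite{BCDF,CDY}. The resulting prediction for the space-time correlations was written down by Doyon and Spohn \cite{DS}.

For a long time the only Hamiltonian system for which this could be proved at positive density was the gas of hard rods \cite{BDS,S82,FFGS,FO}. Recently Aggarwal and Nicoletti \cite{AN} treated the Toda lattice in thermal equilibrium, under a smallness condition on the density; see also \cite{AN2} for the hydrodynamic limit. Their starting point is a tridiagonal Lax matrix with independent entries and localized eigenvectors. Here we deal with a fluid in which every pair of particles interacts, so that the Lax matrix is full and its entries are dependent.

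The Hamiltonian and the Lax matrix are
\begin{equation}\label{H}
H=\frac12\sum_{j=1}^Np_j^2+\sum_{j<k}\frac{g^2}{4\sinh^2\frac{q_j-q_k}2}=\frac12\tr L^2,
\qquad
L_{jk}=p_j\delta_{jk}+\frac{\ri g(1-\delta_{jk})}{2\sinh\frac{q_j-q_k}2},
\end{equation}
where $g>0$ and the phase space is $M_N=\{q_1<\dots<q_N\}\times\R^N$. Following Spohn \cite[Chapter 11]{S}, we confine the particles to approximately $[-\ell/2,\ell/2]$ by exponential walls. The (grand canonical) generalized Gibbs ensemble is the probability measure
\begin{equation}\label{GGE}
\P=\frac1{Z_\ell}\exp\Big(-\tr V(L)-2e^{-\ell/2}\sum_j\cosh q_j\Big)\,dq\,dp
\quad\text{on}\quad\bigsqcup_{N\ge0}M_N .
\end{equation}
Throughout, $V$ is any continuous function with $V(\la)\ge|\la|/C-C$ for some $C>0$. Thermal equilibrium is the case $V(\la)=\beta(\la^2/2-\mu)$. The random initial point evolves by the flow of $H$. We observe it at distances and times of order
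\begin{equation}
T=\ell^\gamma,\qquad 0<\gamma<1\ \text{fixed},\qquad \ell\to\infty,
\end{equation}
that is, far from the walls.

Let $\cP$ be the space of continuous real functions of at most polynomial growth. Each $f\in\cP$ gives a conserved charge $\tr f(L)$, and the amount of it lying to the right of $x$ is
\begin{equation}\label{Q}
Q_f(x,t)=\sum_{j:\,q_j(t)>x}f(L(t))_{jj}.
\end{equation}
Thus $-\partial_xQ_f$ is the density of the charge and $\partial_tQ_f$ is its current. The choices $f=1,\la,\la^2/2$ give particle number, momentum and energy.

The answer is expressed through the two-body scattering shift and two integral equations,
\begin{equation}\label{TBA}
G(\la)=\log\Big(1+\frac{g^2}{\la^2}\Big),\qquad
n=e^{-V-G*n},\qquad f^\dr+G*(nf^\dr)=f .
\end{equation}
These are the thermodynamic Bethe ansatz (TBA) equation and the dressing equation. With $\mathrm{id}(\la)=\la$ we put
\begin{equation}\label{srv}
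P=\int n,\qquad s=1^\dr,\qquad\rho=ns,\qquad v=\mathrm{id}^\dr/s .
\end{equation}
We shall prove that $\ell^{-1}\log Z_\ell\to P$, that $\rho$ is the density of Lax eigenvalues per unit length, and that
\begin{equation}\label{main}
\frac1{\sqrt T}\Big[Q_f(Tx,Tt)-Q_f(0,0)-T\int\rho f\,(tv-x)\,d\la\Big]\Longrightarrow B_f(x,t).
\end{equation}
Here the $B_f$ are jointly Gaussian and centred, with
\begin{equation}\label{cov}
\E\,B_f(x,t)B_{\tilde f}(\tilde x,\tilde t)=\int\rho\,f^\dr\tilde f^\dr\,\Gamma(x-tv,\tilde x-\tilde tv)\,d\la,
\qquad\Gamma(a,b)=\frac{|a|+|b|-|a-b|}2 .
\end{equation}
The convergence is uniform on compact sets and includes all moments. It gives the average currents $\int\rho vf$, the correlation functions $\int\rho f^\dr\tilde f^\dr\delta(x-vt)\,d\la$ of \cite{DS}, and the Brownian motion of a tagged particle.

The joint law of the Lax eigenvalues under \eqref{GGE} was found by Spohn \cite{S}, who derived the TBA equation from it by a mean-field argument. The density of states was studied numerically in \cite{KKKS}. We know of no earlier proof of the static formulae, whose Toda analogues are established in \cite{GM,GGKL}, nor of any of the dynamical ones.

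Our tool is Ruijsenaars' action-angle map \cite{R}, which arises \cite{FK} from a Hamiltonian reduction of the Kazhdan-Kostant-Sternberg type \cite{KKS}. It turns $e^q$ into a Cauchy matrix, and so turns $Q_f$ into an average over the subsets of the Lax spectrum. The idea that such a sum of Cauchy minors is governed by a quadratic maximization goes back to Lax and Levermore \cite{LL}. Expansions centred at an observation point are used for KdV solitons by Doyon \cite{Do}, and our threshold equations are relatives of the semiclassical Bethe equations of \cite{DHY,Do}. We add two ingredients. The first is a comparison of \eqref{GGE} with a Poisson process, which gives the statics with a nearly optimal error. The second is a conditioning argument on a decreasing sequence of scales, which linearizes the maximization with an error smaller than the fluctuations. The outcome resembles Bahadur's representation of sample quantiles \cite{Ba}.

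The paper is arranged as follows. Section \ref{sec:2} recalls the action-angle variables and prepares the deterministic lemmas. Section \ref{sec:3} solves the static problem, with Theorem \ref{thm:static} as its result. Section \ref{sec:4} treats the dynamics, and our main result is Theorem \ref{thm:main} in Subsection \ref{sub:4.4}. Section \ref{sec:5} comments on its scope and on open problems. Two auxiliary proofs are placed in appendices.

\section{Description of the fluid in dual variables}\label{sec:2}

We first rewrite the ensemble in action-angle variables. We then record the properties of \eqref{TBA}, and prove a stability lemma that will serve for both the statics and the dynamics. The letter $C$ denotes positive constants that are independent of $\ell$.

\subsection{The action-angle map}\label{sub:2.1}

Given distinct real numbers $\la_1,\dots,\la_N$, let $\sG$ be the symmetric matrix with entries $G_{jk}=G(\la_j-\la_k)$ for $j\ne k$ and $G_{jj}=0$.

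Put $A=\diag(e^{q_j})$ and let $\chi$ be the column vector with entries $e^{q_j/2}$. The matrix $L$ obeys the rank one constraint
\begin{equation}
[A,L]+\ri gA=\ri g\,\chi\chi^\dagger .
\end{equation}
In an orthonormal eigenbasis of $L$ with suitable phases, this forces $A$ to take the form
\begin{equation}\label{Cauchy}
\hat A_{jk}=\frac{\ri g\,e^{(a_j+a_k)/2}}{\la_k-\la_j+\ri g},\qquad a_j\in\R .
\end{equation}
Since $A$ is invertible, the eigenvalues $\la_j$ of $L$ are distinct. Define $\phi_j=a_j-\frac12\sum_kG_{jk}$. We quote the following theorem of Ruijsenaars \cite{R}; see also \cite{FK} and \cite[Chapter 11]{S}.

\begin{proposition}\label{prop:R}
With the eigenvalues in increasing order, $(q,p)\mapsto(\la,\phi)$ is a diffeomorphism of $M_N$ onto itself, and $\sum dq_j\wedge dp_j=\sum d\phi_j\wedge d\la_j$. In particular it preserves Lebesgue measure, and the flow of $H$ is $\la(t)=\la$, $\phi(t)=\phi+t\la$.
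\end{proposition}

By Cauchy's determinant formula, the principal minors of $\hat A$ are
\begin{equation}\label{minor}
\det\hat A_I=\exp\Big(\sum_{j\in I}a_j-\frac12\sum_{j,k\in I}G_{jk}\Big),\qquad I\subset\{1,\dots,N\}.
\end{equation}
Hence $\tr A^{\pm1}=\sum_j\exp(\pm\phi_j+\frac12\sum_kG_{jk})$. Dropping the ordering of the $\la_j$, we recover Spohn's expression of \eqref{GGE}:
\begin{equation}\label{law}
\P=\frac1{Z_\ell\,N!}\prod_{j=1}^Ne^{-V(\la_j)}\exp\big(-2e^{-\ell_j/2}\cosh\phi_j\big)\,d\la_j\,d\phi_j,
\qquad \ell_j:=\ell-\sum_kG_{jk}.
\end{equation}
Thus the angles are independent given the spectrum $\bla=(\la_1,\dots,\la_N)$. The spectrum itself has the weight $\frac1{N!}\prod_je^{-V(\la_j)}h(\ell_j)$, where
\[
h(u)=\int_\R\exp(-2e^{-u/2}\cosh\phi)\,d\phi=2K_0(2e^{-u/2}).
\]
The function $h$ is increasing. By the asymptotics of the Bessel function $K_0$, there is a constant $C_0$ with
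\begin{equation}\label{h}
(u-C_0)_+\le h(u)\le u_++C_0\quad(u\in\R),\qquad h(-u)\le C_0e^{-u}\quad(u\ge0).
\end{equation}

\subsection{The TBA equation and the dressing}\label{sub:2.2}

The next lemma, proved in Appendix \ref{app:A}, shows that \eqref{TBA} and \eqref{srv} make sense for every $V$.

\begin{lemma}\label{lem:TBA}
The TBA equation has a unique solution with $0\le n\le e^{-V}$, and it is continuous and positive. For $f\in\cP$ the dressing equation has a unique solution $f^\dr\in\cP$, and $f^\dr-f$ is bounded. Moreover $\int nf\tilde f^\dr=\int nf^\dr\tilde f$ for $f,\tilde f\in\cP$, and
\[
(1+2\pi g\|n\|_\infty)^{-1}\le s=1-G*\rho\le1 .
\]
\end{lemma}

In particular $v$ is continuous and $|v(\la)|\le C(1+|\la|)$.

\subsection{A stability lemma}\label{sub:2.3}

Let $K\ge1$. We call a family of distinct points $\la_1,\dots,\la_N$ \emph{$K$-regular} if
\begin{equation}\label{reg}
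G_{jk}\le K\quad\text{for all }j,k,\qquad X\cdot\sG X\ge-K\,X\cdot X\quad\text{for all }X\in\R^N .
\end{equation}

\begin{lemma}\label{lem:reg}
If $0<\Delta\le g$ and $|\la_j-\la_k|\ge\Delta$ for all $j\neq k$, then the family is $K$-regular with $K=4+2\log(g/\Delta)$.
\end{lemma}

The proof is in Appendix \ref{app:B}. For arbitrary real numbers $a_j$, define the energy of a set $I$ and its local fields by
\begin{equation}
\cE(I)=\sum_{j\in I}a_j-\frac12\sum_{j,k\in I}G_{jk},\qquad b_j(I)=a_j-\sum_{k\in I}G_{jk}.
\end{equation}
We call $I$ \emph{stable} if $I=\{j:b_j(I)>0\}$. If no local field vanishes, then a maximizer of $\cE$ is stable.

\begin{lemma}\label{lem:stab}
Let the family be $K$-regular. Let $d\in\R^N$ and $I_0=\{j:d_j>0\}$, and suppose that $|b_j(I_0)-d_j|\le\eta$ for all $j$. For $u>0$ put $M=\#\{j:|d_j|\le2u\}$.
\begin{itemize}
\item[(a)] If $u\ge\eta+K$, then every stable set $I$ satisfies $|I\triangle I_0|\le2M$.
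\item[(b)] If $u\ge\eta+K+\log N$ and $I$ is chosen with probability proportional to $e^{\cE(I)}$, then the mean of $|I\triangle I_0|$ is at most $2M+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $S=I\triangle I_0$ and $\delta=\one_I-\one_{I_0}$. Then $\delta_jd_j=-|d_j|$ for $j\in S$, and
\[
\delta\cdot b(I)=\delta\cdot b(I_0)-\delta\cdot\sG\delta,\qquad
\cE(I)-\cE(I_0)=\delta\cdot b(I_0)-\tfrac12\delta\cdot\sG\delta .
\]
By \eqref{reg}, both quantities are at most $\sum_{j\in S}(\eta+K-|d_j|)$. We also have
\[
\sum_{j\in S}(u-|d_j|)\le u(2M-|S|),
\]
because at most $M$ terms exceed $-u$ and none exceeds $u$. If $I$ is stable, then $\delta\cdot b(I)\ge0$, which gives (a). In case (b), the probability of $I$ is at most $e^{\cE(I)-\cE(I_0)}\le N^{-|S|}e^{u(2M-|S|)}$. Thus $|S|=2M+i$ has probability at most $e^{-i}$ for $i\ge1$, and $\sum_iie^{-i}<1$.
\end{proof}

\section{Solution of the static problem}\label{sec:3}

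In this section we determine the law of large numbers for the spectrum, with an error bound strong enough for the fluctuation theory.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\ell^{-k})$ for every $k$. As is customary in random matrix theory, we write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\ell^\eps Y$ w.o.p.\ for every $\eps>0$. For vectors we use the maximum norm $\|\cdot\|$. A function $F\in\cP$ is identified with the vector $(F_j)=(F(\la_j))$.

\subsection{A priori estimates}\label{sub:3.1}

Removing some eigenvalues increases the numbers $\ell_j$ of the remaining ones. As $h$ is increasing, \eqref{law} gives
\begin{equation}\label{fact}
\E\sum_{j_1,\dots,j_k\ \text{distinct}}\frac{\Phi(\la_{j_1},\dots,\la_{j_k})}{h(\ell_{j_1})\cdots h(\ell_{j_k})}
\le\int_{\R^k}\Phi(\la_1,\dots,\la_k)\prod_{i=1}^ke^{-V(\la_i)}d\la_i
\end{equation}
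for every measurable $\Phi\ge0$. For large $\ell$ we have $h(\ell_j)\le2\ell$, so the $k$-point intensity of the spectrum is at most $(2\ell)^k\prod_ie^{-V(\la_i)}$. It follows that
\begin{equation}\label{apriori}
N\prec\ell,\qquad\Lambda:=\max_j|\la_j|\prec1,\qquad
\P\big(\min_{j\ne k}|\la_j-\la_k|<\Delta\big)\le C\ell^2\Delta .
\end{equation}
It also follows that every moment of $N$ and of $\sum_j|F_j|$, $F\in\cP$, grows at most polynomially in $\ell$. Finally, \eqref{fact} with $k=1$ and \eqref{h} give
\begin{equation}\label{neg}
\P(\min_j\ell_j<-u)\le Ch(-u)\le Ce^{-u},\qquad u\ge0 .
\end{equation}

\subsection{Comparison with a Poisson process}\label{sub:3.2}

For $\ell'>0$, let $\Pi=\{(\la_j,y_j)\}$ be the Poisson process on $\R\times[0,\ell']$ with intensity $n(\la)\,d\la\,dy$. We apply the notions of Subsection \ref{sub:2.3} to $\Pi$, with $a_j=\ell'-y_j$. For a finite family $\bla$ put
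\[
\ell'_j=\ell'-\sum_kG_{jk},\qquad Y(\la)=\ell'-\sum_kG(\la-\la_k).
\]
A subset $I\subset\Pi$ with first coordinates $\bla$ is stable precisely when its points satisfy $y_j<\ell_j'$ and all other points of $\Pi$ satisfy $y\ge Y(\la)$.

If all $\ell'_j$ are positive, we define the random \emph{completion} $(\Pi,I)$ of $\bla$ as follows. The set $I$ consists of the points $(\la_j,y_j)$, with $y_j$ independent and uniform on $[0,\ell'_j]$. The set $\Pi\setminus I$ is an independent Poisson process of intensity $n\,d\la\,dy$ on $\{Y_+(\la)\le y\le\ell'\}$. The multivariate Mecke formula \cite[Chapter 4]{LP} says that, for $\Phi\ge0$,
\begin{equation}\label{Mecke}
\E_{\rm Poi}\sum_{I\ \text{stable}}\Phi(\Pi,I)=\int\E\big[\Phi(\text{completion of }\bla)\big]\,\nu(d\bla),
\end{equation}
where
\[
\nu(d\bla)=\frac1{N!}\,e^{-\int nY_+}\prod_{j=1}^Nn(\la_j)(\ell'_j)_+\,d\la_j .
\]
The role of the TBA equation is to relate $\nu$ to the Gibbs weight. Indeed, $e^{-V}=ne^{G*n}$ and $\sum_j(G*n)(\la_j)=\ell'P-\int nY$. Writing $Y=Y_+-Y_-$, we get
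\begin{equation}\label{key}
\frac1{N!}\prod_je^{-V(\la_j)}(\ell'_j)_+\,d\la_j=\exp\Big(\ell'P+\int nY_-\Big)\,\nu(d\bla).
\end{equation}
Almost surely $\Pi$ has a stable subset, so the total mass of $\nu$ is at least $1$. Taking $\ell'=\ell-C_0$ and using \eqref{h}, we obtain
\begin{equation}\label{lower}
Z_\ell\ge e^{(\ell-C_0)P}.
\end{equation}

For the opposite comparison, fix $0<\eps<1/10$ and set $K=\ell^\eps$, $\ell'=\ell+K$. Let $\cA$ be the event that $\ell_j\ge-K/2$ for all $j$. It holds w.o.p.\ by \eqref{neg}, and on it $0<h(\ell_j)\le\ell'_j$. On $\cA$ we complete the Gibbs distributed spectrum as above, and we keep the symbol $\P$ for the joint law. Call $(\Pi,I)$ \emph{tame} if
\begin{itemize}
\item[(i)] $|\Pi|\le\ell^2$, and the first coordinates of $\Pi$ lie in $[-K,K]$ and are $K$-regular;
\item[(ii)] at most $K^2$ points of $\Pi$ have $|b_j(I)|\le2K$.
\end{itemize}

\begin{proposition}\label{prop:comp}
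With overwhelming probability, $\cA$ holds and the completion is tame. For large $\ell$ and every set $\cB$ of configurations,
\begin{equation}\label{comp}
\P(\cA,\ \text{tame},\ \Pi\in\cB)\le Z_\ell^{-1}e^{\ell P+K^3}\,\P_{\rm Poi}(\cB).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{fact} and $n\le e^{-V}$, the $k$-point intensity of the first coordinates of $\Pi$ is at most $(4\ell)^k\prod_ie^{-V(\la_i)}$. So, as in \eqref{apriori}, w.o.p.\ there are at most $\ell^2$ of them, they lie in $[-K,K]$, and their gaps exceed $e^{-K/4}$. Lemma \ref{lem:reg} gives (i).

Given $\bla$, a point of $I$ has $b_j(I)=\ell_j'-y_j\le2K$ with probability at most $2K/h(\ell_j)$, independently of the others. The number of points outside $I$ with $|b_j(I)|\le2K$ is Poisson, with mean at most $2KP$. By \eqref{fact}, the $k$-th factorial moment of the number in (ii) is therefore at most $(CK)^k$. Hence (ii) holds w.o.p.

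Next we bound $Y_-$ on $\cA$. The function $G$ is even, and it is decreasing and convex on $(0,\infty)$. If $\la_i<\la_j$ are neighbouring eigenvalues, then $\sum_{k\ne i,j}G(\la-\la_k)$ is convex on $[\la_i,\la_j]$, and it is less than $\ell'$ at both ends. Outside the range of the spectrum the same argument works with monotonicity in place of convexity. Thus $Y_-(\la)\le2G(\dist(\la,\bla))$, and for $N\le\ell^2$,
\[
\int nY_-\le2PG(\ell^{-2})+2N\|n\|_\infty\int_{|\la|<\ell^{-2}}G\le C\log\ell .
\]
By \eqref{key}, the law of $\bla$ restricted to $\cA\cap\{N\le\ell^2\}$ is at most $Z_\ell^{-1}e^{\ell'P}\ell^C\nu$.

By \eqref{Mecke}, it remains to bound the number of stable $I$ for which $(\Pi,I)$ is tame, for a given $\Pi$. If $I_0$ is one of them, apply Lemma \ref{lem:stab}(a) with $d=b(I_0)$, $\eta=0$ and $u=K$. Every stable set differs from $I_0$ in at most $2K^2$ points, so there are at most $(\ell^2+1)^{2K^2}$ such sets. Since $e^{KP}\ell^C(\ell^2+1)^{2K^2}\le e^{K^3}$ for large $\ell$, \eqref{comp} follows.
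\end{proof}

\subsection{The free energy and the density of states}\label{sub:3.3}

We can now state the result of this section.

\begin{theorem}\label{thm:static}
For every $\eps>0$ we have $\log Z_\ell=\ell P+O(\ell^\eps)$. For every $F\in\cP$,
\begin{equation}\label{LLN}
\sum_kF(\la_k)=\ell\int\rho F+O_\prec(\sqrt\ell),\qquad
\sG F=\ell\,G*(\rho F)+O_\prec(\sqrt\ell).
\end{equation}
In particular, $\ell_j=\ell s(\la_j)+O_\prec(\sqrt\ell)$ simultaneously for all $j$.
\end{theorem}

\begin{proof}
Taking for $\cB$ the set of all configurations in \eqref{comp} gives $Z_\ell\le2e^{\ell P+K^3}$. Together with \eqref{lower}, this proves the first assertion, as $\eps$ is arbitrary. By \eqref{lower} and Proposition \ref{prop:comp}, any property of $\Pi$ that fails with Poisson probability at most $e^{-K^4/C}$ holds w.o.p.\ for the completion.

For the points of $\Pi$ put $d_j=\ell's(\la_j)-y_j$ and $I_0=\{j:d_j>0\}$. Under $\P_{\rm Poi}$, the first coordinates of $I_0$ form a Poisson process of intensity $\ell'\rho$. Let $F_K=F\one_{[-K,K]}$ and $G_K=\min(G,K)$, and choose $p\ge0$ such that $|F_K|\le K^p$ for large $\ell$. Put $U=\sqrt\ell K^4$. By Bernstein's inequality, the following bounds hold outside an event of Poisson probability $e^{-K^4/C}$:
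\begin{gather*}
\Big|\sum_{k\in I_0}F_K(\la_k)-\ell'\int\rho F_K\Big|\le\sqrt\ell K^{p+2},\qquad
\#\{j:|d_j|\le2U\}\le8PU,\\
\Big|\sum_{k\in I_0\setminus\{j\}}G_K(\la_j-\la_k)F_K(\la_k)-\ell'\big(G_K*(\rho F_K)\big)(\la_j)\Big|\le\sqrt\ell K^{p+3}
\quad\text{for all }j\in\Pi .
\end{gather*}
For the last bound, the Mecke formula is used to sum the probabilities over $j$. We include in the event the same bounds for $F=1$ and $p=0$.

On a tame configuration the truncations do not affect the sums. They change the integrals by $O(e^{-K/C})$. Since $G*\rho=1-s$, the bound for $F=1$ gives $|b_j(I_0)-d_j|\le2\sqrt\ell K^3$. Lemma \ref{lem:stab}(a) with $u=U$ now shows that $|I\triangle I_0|\le16PU$. So replacing $I_0$ by $I$ changes the above sums by at most $C\sqrt\ell K^{p+5}$. The first coordinates of $I$ are the Lax eigenvalues, $\ell'-\ell=K$, and $\eps$ is arbitrary. This proves \eqref{LLN}, and the last assertion is the case $F=1$.
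\end{proof}

\section{Characterization of the fluctuations}\label{sec:4}

In Subsection \ref{sub:4.1} we show that $Q_f(x,t)$ is, up to a small error, the sum of $f(\la_j)$ over those $j$ whose angle $\phi_j$ exceeds a threshold $\theta_j$. The thresholds solve a nonlinear equation that involves the angles themselves. Subsection \ref{sub:4.2} introduces the conditioning that lets us solve it, and Subsection \ref{sub:4.3} reduces $Q_f$ to a sum of independent terms. The limit theorem follows in Subsection \ref{sub:4.4}.

From now on $K$ denotes the random constant of Lemma \ref{lem:reg}, with $\Delta$ the minimum of $g$ and the gaps of the spectrum. By \eqref{apriori}, $K\prec1$. The angles $\phi_j$ are always those at time zero.

\subsection{Reduction to a threshold equation}\label{sub:4.1}

For $\theta\in\R^N$ put $\sigma_j(\theta)=\frac12$ if $\phi_j>\theta_j$, and $\sigma_j(\theta)=-\frac12$ otherwise. To a space-time point $(x,t)$ we attach the vector $\xi$ with $\xi_j=x-t\la_j$, and we define the \emph{residual}
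\begin{equation}
r(\theta,\xi)=\theta-\xi-\sG\sigma(\theta).
\end{equation}

\begin{proposition}\label{prop:thr}
For any phase point, any $(x,t)$ and any $\theta$, let $u\ge\|r(\theta,\xi)\|+K+\log N$ and $M=\#\{j:|\phi_j-\theta_j|\le2u\}$. Then
\[
\Big|Q_f(x,t)-\sum_jf_j\big(\sigma_j(\theta)+\tfrac12\big)\Big|\le C(1+\Lambda+M)\max_j|f_j| .
\]
\end{proposition}

\begin{proof}
At any time $|L_{j,j+1}|\le\Lambda$, so $q_{j+1}-q_j\ge1/(C(1+\Lambda))$. Hence $\sum_je^{-|q_j-x|}\le C(1+\Lambda)$. As $|f(L)_{jj}|\le\max_k|f_k|$, we may replace the indicator of $q_j>x$ in \eqref{Q} by $(1+e^{x-q_j})^{-1}$, within the allowed error. The result is
\[
\tr\big(f(L)A(e^x+A)^{-1}\big)=\frac d{d\tau}\Big|_{\tau=0}\log\det\big(1+e^{-x}e^{\tau f(L)}A\big),
\]
with $L$ and $A$ taken at time $t$.

Expand the determinant in the eigenbasis of $L$, using \eqref{minor} and Proposition \ref{prop:R}. The derivative equals the mean of $\sum_{j\in I}f_j$, where $I$ has probability proportional to $e^{\cE(I)}$ and $\cE$ is formed with
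\[
a_j=\phi_j-\xi_j+\tfrac12\sum_kG_{jk}.
\]
For $I_0=\{j:\phi_j>\theta_j\}$ the local fields are $b(I_0)=\phi-\xi-\sG\sigma(\theta)=\phi-\theta+r(\theta,\xi)$. Now apply Lemma \ref{lem:stab}(b) with $d=\phi-\theta$.
\end{proof}

\subsection{Windows}\label{sub:4.2}

Fix $\alpha_0$ with $\max(\frac12,\gamma)<\alpha_0<1$ and put $R_0=\ell^{\alpha_0}$. By Theorem \ref{thm:static} and Lemma \ref{lem:TBA}, w.o.p.\ all $\ell_j$ are at least $\ell/C$. Then the conditional density of $\phi_j$ on $[-R_0,R_0]$ is $h(\ell_j)^{-1}(1+O(e^{-\ell/C}))$. We replace this density, on that interval, by its average. The law of the spectrum is unchanged, and $\P$ changes by $O(\ell^{-k})$ in total variation, for every $k$. Since $|Q_f|\le N\max_j|f_j|$, neither limit laws nor limits of moments are affected. We work with the modified law from here on.

\begin{definition}\label{def:win}
A \emph{window} of radius $R=\ell^\alpha$, $\alpha>0$, consists of a $\sigma$-field $\cF$, a random set $J$ of indices and a random centre $c\in\R^N$, with the following properties.
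\begin{itemize}
\item[(W1)] The spectrum, $J$, $c$ and the angles $\phi_j$ with $j\notin J$ are $\cF$-measurable, and $|\phi_j-c_j|>R$ for $j\notin J$. Given $\cF$, the angles $\phi_j$ with $j\in J$ are independent and uniform on $[c_j-R,c_j+R]$.
\item[(W2)] Let $w$ be the diagonal matrix with entries $w_j=\one_J(j)/(2R)$. For each $F\in\cP$,
\[
\sum_jw_jF_j=\int nF+O_\prec(R^{-1/2}),\qquad\sG wF=G*(nF)+O_\prec(R^{-1/2}).
\]
\end{itemize}
\end{definition}

Note that $|J|\prec R$. With a window we associate
\begin{equation}
\langle X,\tilde X\rangle_w=\sum_jw_jX_j\tilde X_j,\qquad\bar\sigma_j=\one_{J^c}(j)\,\sigma_j(c),\qquad\omega=c-\sG\bar\sigma .
\end{equation}
We call $\omega$ the \emph{offset}. A vector $\theta$ is \emph{admissible} if it is $\cF$-measurable and $\|\theta-c\|\le R/2$. When this inequality is only known w.o.p., we redefine $\theta$ to be $c$ on the exceptional event. The estimates below are uniform in the choice of admissible vectors.

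\begin{lemma}\label{lem:win}
Every window has the following properties.
\begin{itemize}
\item[(a)] The matrix $\sD=(1+\sG w)^{-1}$ exists w.o.p., and $\langle\sD X,\tilde X\rangle_w=\langle X,\sD\tilde X\rangle_w$. Its operator norm for $\|\cdot\|$ is $O_\prec(1)$, and $\sD F=F^\dr+O_\prec(R^{-1/2})$ for $F\in\cP$.
\item[(b)] For admissible $\theta$,
\begin{align}
\sigma(\theta)&=\bar\sigma-w(\theta-c)+m(\theta),\label{sig}\\
r(\theta,\xi)&=\omega-\xi+(1+\sG w)(\theta-c)-\sG m(\theta).\label{res}
\end{align}
Here the $m_j(\theta)$ vanish for $j\notin J$, are bounded by $1$, and are independent and centred given $\cF$. Moreover $\sG m(\theta)\prec\sqrt R$.
\item[(c)] Let $\theta$ be admissible and $R'=\ell^{\alpha'}$ with $0<\alpha'<\alpha$. Put $J'=\{j\in J:|\phi_j-\theta_j|\le R'\}$ and $c'=\theta$, and let $\cF'$ be generated by $\cF$, $J'$ and the angles $\phi_j$ with $j\notin J'$. These data form a window of radius $R'$, the \emph{subwindow at $\theta$}. Its offset satisfies, for every $\xi$,
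\begin{equation}\label{off}
\omega'-\xi=r(\theta,\xi)+O_\prec(\sqrt{R'}).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) With overwhelming probability $K\le R$. Suppose that $X+\sG wX=\tilde X$. By \eqref{reg}, $\langle X,\sG wX\rangle_w\ge-\frac12\langle X,X\rangle_w$, whence $\|X\|_w\le2\|\tilde X\|_w$ for the associated seminorm. By the Cauchy-Schwarz inequality,
\[
\|X\|\le\|\tilde X\|+K(\tr w)^{1/2}\|X\|_w\le(1+2K\tr w)\|\tilde X\| .
\]
This gives invertibility and the norm bound, as $\tr w\prec1$. The symmetry follows from that of $w(1+\sG w)$. By (W2), $(1+\sG w)F^\dr=F+O_\prec(R^{-1/2})$, and we apply $\sD$ to this.

(b) For $j\notin J$ we have $\sigma_j(\theta)=\bar\sigma_j$. For $j\in J$ the conditional mean of $\sigma_j(\theta)$ is $-(\theta_j-c_j)/(2R)$. This gives \eqref{sig} and hence \eqref{res}. The bound on $\sG m(\theta)$ is Hoeffding's inequality, since $K\prec1$ and $|J|\prec R$.

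(c) Property (W1) is clear from $R'\le R/2$. Given $\cF$, each $j\in J$ belongs to $J'$ independently with probability $R'/R$. So $w'_j$ has conditional mean $w_j$, and Bernstein's inequality gives
\[
\sum_j(w'_j-w_j)X_j\prec R'^{-1/2}\|X\|
\]
for every $\cF$-measurable vector $X$. This proves (W2). Finally, \eqref{off} is \eqref{res} for the subwindow, evaluated at its centre.
\end{proof}

We attach primes to all objects that belong to a subwindow. By \eqref{res}, the natural approximate solution of the threshold equation is
\begin{equation}\label{theta}
\theta^\xi:=c+\sD(\xi-\omega),\qquad\text{for which}\quad r(\theta^\xi,\xi)=-\sG m(\theta^\xi)\prec\sqrt R,
\end{equation}
provided that $\theta^\xi$ is admissible. (On the negligible event $K>R$ we set $\sD=1$.)

\begin{lemma}\label{lem:desc}
For every $\alpha\in(0,\alpha_0]$ there is a window of radius $\ell^\alpha$ whose offset satisfies $\omega\prec\ell^\delta$ for some $\delta<\alpha$.
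\end{lemma}

\begin{proof}
For $\alpha=\alpha_0$ take $c=0$ and $J=\{j:|\phi_j|\le R_0\}$, and let $\cF$ be generated by the spectrum, $J$ and the angles outside $J$. Then (W1) holds. Given the spectrum, the $w_j$ are independent. By \eqref{h} and Theorem \ref{thm:static}, their means are
\[
\frac{1+O_\prec(\ell^{-1/2})}{\ell s(\la_j)} .
\]
So (W2) follows from \eqref{LLN}, applied to $F/s$, and from Bernstein's inequality. Given the spectrum and $J$, the signs of the angles outside $J$ are independent and symmetric. Hence $\omega=-\sG\bar\sigma\prec\sqrt\ell$, and we may take $\delta=\frac12$.

Suppose that the claim holds for $\alpha$, and let $\alpha/2<\alpha'<\alpha$. Then $\theta^0-c=-\sD\omega\prec\ell^\delta$, so $\theta^0$ is admissible. By \eqref{off} and \eqref{theta}, the subwindow of radius $\ell^{\alpha'}$ at $\theta^0$ has $\omega'\prec\ell^{\alpha/2}$. So the claim holds for $\alpha'$. Every exponent in $(0,\alpha_0)$ is reached in finitely many such steps.
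\end{proof}

\subsection{Linearization}\label{sub:4.3}

Choose exponents with
\[
\alpha/2<\alpha'<\gamma<\alpha\le\alpha_0,
\]
and put $R=\ell^\alpha$, $R'=\ell^{\alpha'}$. We fix, once and for all, a window of radius $R$ given by Lemma \ref{lem:desc}. We also fix a constant $C_1$ and consider points with $|x|,|t|\le C_1T$. For these $\theta^\xi-c\prec T+\ell^\delta$, so all the vectors $\theta^\xi$ are admissible, outside a single negligible $\cF$-measurable event. For $(x,t)\in\Z^2$ define
\begin{equation}\label{X}
X_f(x,t)=\sum_{j\in J}f^\dr(\la_j)\big[m_j(\theta^\xi)-m_j(\theta^0)\big],
\end{equation}
and extend $X_f$ by bilinear interpolation. Given $\cF$, this is a sum of independent centred terms.

\begin{proposition}\label{prop:lin}
For every $f\in\cP$,
\[
\sup_{|x|,|t|\le C_1T}\Big|Q_f(x,t)-Q_f(0,0)-\int\rho f\,(tv-x)\,d\la-X_f(x,t)\Big|\prec\sqrt{R'}+\frac T{\sqrt R}.
\]
The right-hand side is $O(T^{1/2-\kappa})$ for some $\kappa>0$.
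\end{proposition}

\begin{proof}
Fix an integer point $(x,t)$, and write $\theta=\theta^\xi$ and $m=m(\theta)$. Pass to the subwindow of radius $R'$ at $\theta$, and let $\theta'=\theta+\sD'(\xi-\omega')$ be its approximate solution \eqref{theta}. By \eqref{off} and \eqref{theta},
\begin{equation}\label{step}
\theta'-\theta=\sD'\sG m+O_\prec(\sqrt{R'})\prec\sqrt R .
\end{equation}
Since $\alpha'>\alpha/2$, the vector $\theta'$ is admissible for the subwindow, and so $r(\theta',\xi)\prec\sqrt{R'}$.

Take $u=\ell^\eps\sqrt{R'}$ with $\eps$ small. An index with $|\phi_j-\theta'_j|\le2u$ lies in $J'$. Given $\cF'$, each $j\in J'$ has this property independently, with probability $2u/R'$. So the number of such indices is $O_\prec(u)$, and Proposition \ref{prop:thr} yields
\begin{equation}\label{Q1}
Q_f(x,t)=\sum_jf_j\big(\sigma_j(\theta')+\tfrac12\big)+O_\prec(\sqrt{R'}).
\end{equation}
Moving $x$ and $t$ by at most $1$ changes the residual of $\theta'$ by at most $1+\Lambda$. Therefore \eqref{Q1} holds, with the same right-hand side, simultaneously for all such nearby points. By a union bound it is now enough to prove the estimate of the proposition at each integer point.

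Apply \eqref{sig} in the subwindow to $\theta'$ and to $\theta$, and then use Hoeffding's inequality and \eqref{step}. This gives
\[
\sum_jf_j\big(\sigma_j(\theta')-\sigma_j(\theta)\big)=-\langle f,\sD'\sG m\rangle_{w'}+O_\prec(\sqrt{R'}).
\]
By the symmetry of $\sD'$ and $\sG$,
\[
\langle f,\sD'\sG m\rangle_{w'}=(\sG w'\sD'f)\cdot m=(f-\sD'f)\cdot m .
\]
We add \eqref{sig} for the original window, and obtain from \eqref{Q1}
\begin{equation}\label{Q2}
Q_f(x,t)=\sum_jf_j\big(\bar\sigma_j+\tfrac12\big)-\langle f,\theta-c\rangle_w+(\sD'f)\cdot m+O_\prec(\sqrt{R'}).
\end{equation}

Next we replace $\sD'f$ by $f^\dr$. The difference $\zeta=\sD'f-f^\dr$ is $O_\prec(R'^{-1/2})$, and it is determined by $\cF$ and the set $J'$. Given $\cF$ and $J'$, the $m_j$ are still independent. Their conditional means are bounded by $1$ for $j\in J'$. For $j\in J\setminus J'$ they are bounded by $2R'/R$, because $m_j$ is centred given $\cF$ and $j\in J'$ has probability $R'/R$. So the absolute values of these means add up to $O_\prec(R')$. By Hoeffding's inequality,
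\[
\zeta\cdot m\prec R'^{-1/2}\big(R'+\sqrt R\big)\le2\sqrt{R'} .
\]
Thus \eqref{Q2} holds with $f^\dr$ in place of $\sD'f$, and its main terms no longer refer to the subwindow.

Finally, subtract the same formula for the point $(0,0)$. By Lemma \ref{lem:win}(a),
\begin{equation}\label{Dxi}
\theta^\xi-\theta^0=\sD\xi=s\,(x-tv)+O_\prec(T/\sqrt R).
\end{equation}
So (W2) gives $\langle f,\theta^\xi-\theta^0\rangle_w=\int\rho f\,(x-tv)\,d\la+O_\prec(T/\sqrt R)$, which proves the estimate. The last assertion follows from $\alpha'<\gamma<\alpha$.
\end{proof}

\subsection{The Gaussian limit and its consequences}\label{sub:4.4}

Denote by $B_f^\ell(x,t)$ the left-hand side of \eqref{main}. It has small jumps, so we specify the mode of convergence. We say that processes converge \emph{in law, locally uniformly} if on each compact set they differ, by a term tending to zero in probability in the supremum norm, from continuous processes that converge in law for that norm. Our main result is the following.

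\begin{theorem}\label{thm:main}
Let $g>0$, let $V$ be continuous with $V(\la)\ge|\la|/C-C$, and let $T=\ell^\gamma$ with $0<\gamma<1$. As $\ell\to\infty$, the fields $B^\ell_f$ converge in law, locally uniformly on $\R^2$ and jointly for any finite set of functions $f\in\cP$. The limits are the continuous centred Gaussian fields $B_f$ with covariance \eqref{cov}. Every moment of the supremum of $|B_f^\ell|$ over a compact set stays bounded, and hence all joint moments converge.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lin}, we may replace $B_f^\ell$ by $T^{-1/2}X_f(T\cdot,T\cdot)$. Events of probability $O(\ell^{-k})$ for all $k$ do not contribute to the moments of $B_f^\ell$, by the bound $|Q_f|\le N\max_j|f_j|$ and Subsection \ref{sub:3.1}.

Let $z,\tilde z\in\Z^2$, with associated vectors $\xi,\tilde\xi$. Given $\cF$, the variable $m_j(\theta^\xi)-m_j(\theta^{\tilde\xi})$ is, up to its sign, the centred indicator of the event that $\phi_j$ lies between $\theta_j^\xi$ and $\theta_j^{\tilde\xi}$. The probability of this event is
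\[
\pi_j=w_j\big|(\sD(\xi-\tilde\xi))_j\big|\le Cw_j(1+|\la_j|)\,|z-\tilde z| ,
\]
where the inequality holds w.o.p.\ by Lemma \ref{lem:win}(a). For $k\ge2$, Rosenthal's inequality and (W2) give
\[
\E\big[|X_f(z)-X_f(\tilde z)|^k\,\big|\,\cF\big]
\le C_k\Big(\sum_j\pi_j|f_j^\dr|^2\Big)^{k/2}+C_k\sum_j\pi_j|f^\dr_j|^k\le C_k'\,|z-\tilde z|^{k/2}.
\]
This holds on an $\cF$-measurable event of overwhelming probability that does not depend on $z$ and $\tilde z$. The bound extends to the interpolated field. As $X_f(0,0)=0$, Kolmogorov's criterion with $k>4$ gives tightness and the moment bounds for the supremum.

It remains to identify the finite-dimensional limits. Put $d=\sD\xi$ and $\tilde d=\sD\tilde\xi$. By the above description of the summands in \eqref{X},
\[
\E\big[X_f(z)X_{\tilde f}(\tilde z)\,\big|\,\cF\big]
=\sum_jf_j^\dr\tilde f_j^\dr\big[w_j\Gamma(d_j,\tilde d_j)-w_j^2d_j\tilde d_j\big].
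\]
The terms containing $w_j^2$ add up to $O_\prec(T^2/R)$, which is negligible compared to $T$. Let $z/T\to(x,t)$ and $\tilde z/T\to(\tilde x,\tilde t)$. The function $\Gamma$ is Lipschitz and positively homogeneous of degree one. So \eqref{Dxi} and (W2) show that the conditional covariance, divided by $T$, converges in probability to
\[
\int ns\,f^\dr\tilde f^\dr\,\Gamma(x-tv,\tilde x-\tilde tv)\,d\la ,
\]
which is \eqref{cov}. The summands in \eqref{X} are bounded by $2\max_j|f_j^\dr|\prec1$. Hence Lindeberg's theorem applies conditionally on $\cF$, and the limit law does not depend on the conditioning.
\end{proof}

We first spell out the statement for the densities and the currents. For $\psi\in C^1_c(\R)$ put
\[
\Xi_f^\ell(\psi,t)=\frac1{\sqrt T}\Big[\sum_jf(L(Tt))_{jj}\,\psi\Big(\frac{q_j(Tt)}T\Big)-T\int\rho f\int\psi\Big].
\]

\begin{corollary}\label{cor:Euler}
The processes $\Xi^\ell_f(\psi,\cdot)$ converge jointly, in law and in the sense of moments, to centred Gaussian processes with
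\begin{equation}\label{LLcov}
\E\,\Xi_f(\psi,t)\,\Xi_{\tilde f}(\tilde\psi,\tilde t)
=\int d\la\,\rho\,f^\dr\tilde f^\dr\int dy\,\psi(y+vt)\,\tilde\psi(y+v\tilde t).
\end{equation}
The charge carried across the origin, $Q_f(0,Tt)-Q_f(0,0)$, has the drift $Tt\int\rho vf$. After centring and division by $\sqrt T$, it converges to a Brownian motion of variance $\int\rho|v|(f^\dr)^2$ per unit time.
\end{corollary}

\begin{proof}
Since $\int\psi'=0$ and $\int x\psi'(x)dx=-\int\psi$, we have $\Xi_f^\ell(\psi,t)=\int\psi'(x)B_f^\ell(x,t)\,dx$. Two integrations by parts turn \eqref{cov} into \eqref{LLcov}. The second statement is the case $x=0$ of the theorem, as $\Gamma(-tv,-\tilde tv)=|v|\min(t,\tilde t)$ for $t,\tilde t\ge0$.
\end{proof}

Formula \eqref{LLcov} says that the normal mode labelled by $\la$ is a white noise that moves rigidly with the effective velocity $v(\la)$. This is the linearized Euler dynamics of generalized hydrodynamics.

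Now let $q_*(t)$ be the trajectory of the first particle to the right of the origin at time zero. Put $\bar\rho=\int\rho$ and $\bar v=\bar\rho^{-1}\int\rho v$. By Lemma \ref{lem:TBA}, $\bar v=\bar\rho^{-1}\int\la\rho(\la)\,d\la$ is the mean momentum per particle.

\begin{corollary}\label{cor:tag}
The process $T^{-1/2}\big(q_*(Tt)-\bar vTt\big)$, $t\ge0$, converges in law, locally uniformly, to a Brownian motion whose variance per unit time is
\[
\frac1{\bar\rho^{\,2}}\int\rho(\la)\,s(\la)^2\,|v(\la)-\bar v|\,d\la .
\]
\end{corollary}

\begin{proof}
By the theorem, $[0,T]$ contains a particle with probability tending to one, so $q_*$ is defined. The order of the particles is preserved. Therefore $q_*(t)>x$ if and only if $Q_1(x,t)\ge Q_1(0,0)$. For $y\in\R$ we have
\[
Q_1(\bar vTt+y\sqrt T,\,Tt)-Q_1(0,0)=\sqrt T\,\big[B_1^\ell(\bar vt+y/\sqrt T,\,t)-\bar\rho y\big].
\]
Take $y=\bar\rho^{-1}B_1^\ell(\bar vt,t)\pm\eps$. The fields $B_1^\ell$ are tight and asymptotically equicontinuous. So, with probability tending to one, the bracket has the sign $\mp$ for all $t$ in a given compact interval. Hence
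\[
T^{-1/2}\big(q_*(Tt)-\bar vTt\big)-\bar\rho^{-1}B_1^\ell(\bar vt,t)\to0
\]
in probability, locally uniformly in $t$. By \eqref{cov}, the process $B_1(\bar vt,t)$ has the covariance $\min(t,\tilde t)\int\rho s^2|v-\bar v|$.
\end{proof}

\section{Discussion and open problems}\label{sec:5}

We have derived the thermodynamics and the Euler scale equilibrium fluctuations of the Calogero fluid from its Hamiltonian dynamics. The limit \eqref{cov} is a dressed version of the L\'evy-Chentsov field that appears for hard rods \cite{FFGS}, as is the case for the Toda lattice \cite{AN}. Our result holds for every confining $V$, with no smallness condition. Two properties of the scattering shift $G$ make this possible. Its Fourier transform is positive, which gives \eqref{reg} and the invertibility of the dressing. It is also convex on each half-line, which is used in Proposition \ref{prop:comp}. No information on the eigenvectors of $L$ is needed beyond the Cauchy form \eqref{Cauchy}.

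The theorem concerns a finite system whose walls are removed at time zero, and whose size is an arbitrary power of $T$ greater than one. All velocities are bounded by $\Lambda\prec1$, so no particle from the region of the walls reaches the region of observation. We have not constructed the dynamics of the infinite fluid, whereas the results of \cite{AN} are stated for the infinite lattice. Hard walls and the periodic (elliptic) fluid are not covered either, since our proof uses the conditional independence of the angles in \eqref{law}. The numerical results of \cite{KKKS} suggest that the choice of boundary condition is immaterial.

Aggarwal and Nicoletti also define quasi-particles for the Toda lattice and determine their fluctuations, which are related to the Navier-Stokes corrections. For the Calogero fluid, a natural candidate for the position of the $j$-th quasi-particle at time $t$ is the point $x$ at which the threshold $\theta_j^\xi$ crosses $\phi_j$. It would be interesting to develop this into a derivation of the diffusive corrections, and to treat initial states that are only in local equilibrium.

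\appendix

\section{Solvability of the TBA and dressing equations}\label{app:A}

We prove Lemma \ref{lem:TBA}. The function $G$ lies in $L^1\cap L^2$, and
\begin{equation}\label{Gint}
G(\la)=\int_0^g\frac{2\tau\,d\tau}{\la^2+\tau^2},\qquad
\hat G(k)=\frac{2\pi(1-e^{-g|k|})}{|k|}>0 .
\end{equation}

The map $n\mapsto e^{-V-G*n}$ sends the closed convex set $\{0\le n\le e^{-V}\}\subset L^2$ continuously into itself. Its image is relatively compact, because the functions $G*n$ are uniformly bounded and equicontinuous. By Schauder's theorem it has a fixed point, which is continuous and positive. Two fixed points satisfy
\[
\int(n-\tilde n)(\log n-\log\tilde n)=-\int(n-\tilde n)\,G*(n-\tilde n)\le0,
\]
so they coincide.

For the dressing, put $\Psi=1/\hat G$ and $\Psi_0=\Psi(0)=1/(2\pi g)$. The partial fraction expansion of $\coth$ gives
\[
\Psi(k)=\frac{|k|+k\coth(gk/2)}{4\pi}
=\Psi_0+\frac{|k|}{4\pi}+\frac1{\pi g}\sum_{i\ge1}\frac{k^2}{k^2+(2\pi i/g)^2}.
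\]
Thus $\Psi-\Psi_0$ is a sum of the L\'evy exponents of a Cauchy process and of compound Poisson processes. So $e^{-\tau(\Psi-\Psi_0)}$ is the Fourier transform of a probability measure for each $\tau>0$. Let $n_*=\|n\|_\infty$. Integrating over $\tau$, we see that $1/(\Psi+n_*)$ is the Fourier transform of a positive measure $\mathcal R$ of mass $1/(\Psi_0+n_*)$. It satisfies $\mathcal R=G-n_*G*\mathcal R$.

For bounded continuous $F$, the map
\[
u\mapsto\mathcal R*\big(F+(n_*-n)u\big)
\]
is an order preserving contraction of the space of bounded continuous functions. By the last identity, its fixed point obeys $u=G*(F-nu)$. For $f\in\cP$ take $F=nf$. Then $f^\dr=f-u$ solves the dressing equation, and $f^\dr-f$ is bounded.

Any solutions in $\cP$ satisfy
\[
\int nf\tilde f^\dr=\int nf^\dr\tilde f^\dr+\int nf^\dr\,G*(n\tilde f^\dr).
\]
The right-hand side is symmetric and positive definite in $f^\dr$ and $\tilde f^\dr$. This proves both the symmetry and the uniqueness.

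Finally let $f=1$. From $1=\mathcal R*(\Psi_0+n_*)$ we get $s=\mathcal R*(\Psi_0+(n_*-n)s)$. So $s$ is the fixed point for $F=\Psi_0$. Iterating from zero gives $s\ge\Psi_0/(\Psi_0+n_*)$, and then $s=1-G*(ns)\le1$.\qed

\section{Proof of the regularity lemma}\label{app:B}

We prove Lemma \ref{lem:reg}. First, $G_{jk}\le\log(1+g^2/\Delta^2)\le K$. Next, split $G=G_1+G_2$ with
\[
G_1(\la)=\int_\Delta^g\frac{2\tau\,d\tau}{\la^2+\tau^2},\qquad
0\le G_2(\la)=\log\Big(1+\frac{\Delta^2}{\la^2}\Big)\le\frac{\Delta^2}{\la^2}.
\]
The function $G_1$ is positive definite, and $G_1(0)=2\log(g/\Delta)$. Hence
\[
\sum_{j\ne k}G_1(\la_j-\la_k)X_jX_k\ge-2\log(g/\Delta)\,X\cdot X .
\]
The symmetric matrix with off-diagonal entries $G_2(\la_j-\la_k)$ and zero diagonal has row sums at most $2\sum_{i\ge1}i^{-2}<4$. So its spectral norm is less than $4$. Adding the two bounds gives \eqref{reg}.\qed

\end{document}
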